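\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\f}{{\mathbb F}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title{Rationally connected varieties and $p$-adic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A smooth, projective, rationally connected variety $X$ over $\mathbb C$ is simply connected, and Hodge symmetry gives $H^i(X,\OO_X)=0$ for $i>0$. The integral Hodge conjecture for one-cycles on $X$ was proved recently \cite{hu-wu}:
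$$
H_2(X,\z)\quad\mbox{is generated by the classes of rational curves.}
$$

In characteristic $p>0$ one assumes that $X$ is separably rationally connected, or SRC. This means that there is a \emph{very free} curve, a map $f:\p^1\to X$ with $f^*T_X$ ample. Koll\'ar showed that such an $X$ is simply connected, and that families of rational curves detect the fundamental groups of all its open subsets \cite[Thms.~3 and 13]{kol03}. Tian and Xu \cite{tx} proved Voisin's conjecture that curves generate $H^{2n-2}(X,\z_\ell(n-1))$, where $n=\dim X$, for every prime $\ell\neq p$.

This paper treats the remaining prime. There is a difficulty here that has no counterpart for $\ell\ne p$. For a general variety the group $H^{2n-2}(X,\z_p(n-1))$ need not be finitely generated: it can contain the points of a positive dimensional unipotent group. This happens when the Witt vector cohomology $H^3(X,W\OO_X)$ is not finitely generated \cite{ill-ray, mil86}. So the integral Tate conjecture at $p$ involves the cohomology of the structure sheaf, for which Hodge symmetry is not available.

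For SRC varieties it is known that $H^1(X,\OO_X)=0$ \cite{bds, gou}. Rational curves alone do not force such a vanishing. There are unirational K3 surfaces \cite{shioda}, and there is a smooth Fano fourfold with $H^1(X,\OO_X)\neq 0$ \cite{ww}.

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Cohomology is \'etale, except that flat cohomology is used for $\alpha_p$ and $\mu_p$.

\begin{defn}\label{basic.defn}
Let $X$ be a smooth, projective $k$-variety of dimension $n$. Write $B^r\subset Z^r\subset\Omega^r_X$ for the exact and the closed forms. The Cartier operator $C:Z^r\to\Omega^r_X$ is $p^{-1}$-linear and surjective, with kernel $B^r$. Let $W_m\Omega^r_{\log}$ be the logarithmic de Rham--Witt sheaves \cite{ill79}, and set $\nu(r):=W_1\Omega^r_{\log}$. By definition
$$
H^{2n-2}(X,\z_p(n-1)):=\varprojlim_m H^{n-1}(X,W_m\Omega^{n-1}_{\log}).
$$
Curves have classes in this group, and these map to the usual classes in $H^{n-1}(X,\Omega_X^{n-1})$ \cite[II.4]{gros}.

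The \emph{degree} of $\beta\in H^1(X,\Omega^1_X)$ on $f:\p^1\to X$ is its image in $H^1(\p^1,\Omega^1_{\p^1})=k$.
\end{defn}

\begin{rem}[Gerbes]\label{gerbe.rem}
On any $k$-scheme $Y$, the cohomology of $\alpha_p$, resp.\ $\mu_p$, is computed by the $p$th power map of $\OO_Y$, resp.\ $\OO_Y^*$. Hence $d$ and $d\log$ give functorial maps
$$
\delta:H^2(Y,\alpha_p)\to H^1(Y,\Omega^1_Y),\qquad \delta:H^2(Y,\mu_p)\to H^1(Y,\Omega^1_Y).
$$
If $Y$ is smooth then $H^2(Y,\alpha_p)=H^1(Y,B^1)$ and $H^2(Y,\mu_p)=H^1(Y,\nu(1))$, and there is an exact sequence
$$
0\to\nu(1)\to Z^1\stackrel{1-C}{\longrightarrow}\Omega^1_Y\to 0. \eqno{(\ref{gerbe.rem}.1)}
$$
\end{rem}

\section{Statements of the main results}

The first result is the integral Tate conjecture for one-cycles at $p$. Together with \cite[Thm.~1.6]{tx}, it settles the conjecture at every prime for SRC varieties over algebraically closed fields.

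\begin{thm}\label{tate.thm}
Let $X$ be a smooth, projective, SRC variety of dimension $n$ over $k$. Then $H^{2n-2}(X,\z_p(n-1))$ is generated, as a $\z_p$-module, by the classes of finitely many rational curves.
\end{thm}

The finiteness needed for this comes from the following.

\begin{thm}\label{witt.thm}
Let $X$ be a smooth, projective, SRC variety over $k$.
\begin{enumerate}
\item $H^3(X,\mu_p)$ is finite and $H^3(X,W\OO_X)$ has finite length.
\item $H^2(X,\OO_X)=0$. If $H^4(X,\OO_X)=0$, then also $H^3(X,\OO_X)=0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{four.cor}
If in addition $\dim X\leq 4$, then $H^i(X,\OO_X)=0$ for every $i>0$.
\end{cor}

Behind both theorems is a Lefschetz type statement for rational curves, with differential forms in place of the fundamental group. By a \emph{ruled surface} we mean a surface obtained from $\p^1\times(\mbox{a smooth projective curve})$ by blowing up points.

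\begin{thm}\label{lef.thm}
Let $X$ be a smooth, projective, SRC variety over $k$.
\begin{enumerate}
\item A class in $H^1(X,\Omega^1_X)$ is zero if it has degree $0$ on every $f:\p^1\to X$.
\item There are a finite disjoint union $S$ of ruled surfaces and a morphism $S\to X$ such that $H^1(X,\Omega^2_X)\to H^1(S,\Omega^2_S)$ is injective.
\end{enumerate}
\end{thm}

\begin{rem}
Transporting a torsor along a family of genus one curves is an idea of \cite{tx}. There the family joins two singular curves, and the monodromy of the $\ell$-torsion is used. Here it joins a singular curve to a supersingular one, and is used in both directions. The proof of (\ref{lef.thm}.2) is an infinitesimal computation in the spirit of the Penrose transform \cite{epw}.

We do not settle whether $H^i(X,\OO_X)=0$ for all $i>0$ when $\dim X\ge 5$. Nor do we prove the $p$-primary versions of the theorems of \cite{tx} on Griffiths groups and over finite fields. Our approach to these would need a version of (\ref{move.lem}) for cohomology in degrees above 1.
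\end{rem}

\section{Torsors in families}

From now on $X$ is a smooth, projective, SRC variety of dimension $n\geq 1$ over $k$. This section contains two criteria for a torsor to be trivial, (\ref{split.lem}) and (\ref{move.lem}).

\begin{say}[Standard facts]\label{facts}
Let $M\subset\Hom(\p^1,X)$ be the open subscheme of very free maps. It is smooth, and the evaluation $\p^1\times M\to X$ is smooth and surjective \cite[II.3.5, IV.3.9]{kol96}. Moreover $H^0(X,\Omega^r_X)=0$ for $r>0$ \cite[IV.3.8]{kol96}. Since $\Omega^r_X/B^r$ is an extension of $B^{r+1}$ by $\Omega^r_X$, it has no sections either. Therefore
$$
H^1(X,B^r)\to H^1(X,\Omega^r_X)\quad\mbox{is injective for } r>0. \eqno{(\ref{facts}.1)}
$$
\end{say}

\begin{lem}\label{split.lem}
Let $r>0$ and $\eta\in H^1(X,\Omega^r_X)$. If the image of $\eta$ in $H^1(\p^1,f^*\Omega^r_X)$ is zero for every very free $f$, then $\eta=0$.
\end{lem}

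Proof. Let $A\to X$ be the $\Omega^r_X$-torsor given by $\eta$. Consider a family of nodal curves in $X$ on whose fibers the pull-back of $\Omega^r_X$ has no sections. Its $R^0$ is zero, and its $R^1$ is locally free and commutes with base change. So if the base is reduced and $A$ is trivial on a dense set of fibers, then $A$ has a unique section over the whole family. In particular we get a lifting $s:\p^1\times M\to A$.

We show that $s$ descends to $X$. The fiber square of $\p^1\times M$ over $X$ is reduced. So it is enough to check that $s(z_1,f_1)=s(z_2,f_2)$ whenever $f_1(z_1)=f_2(z_2)$. Glue $f_1,f_2$ at these points to get $g:\Gamma\to X$. If $D$ consists of one smooth point on each component of $\Gamma$, then $H^1(\Gamma,g^*T_X(-D))=0$. Thus $g$ deforms to very free maps. By the first paragraph, $A$ has a section over $\Gamma$. It agrees with $s$ on both components by uniqueness. \qed

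\begin{say}[A family of genus one curves]\label{family}
The stack $\bar M_{1,2}$ is irreducible, so any two of its points can be joined by a smooth connected curve. Thus there is a family $E\to T$ of stable 2-pointed genus one curves, over a smooth connected curve, with points $t_0,t_1\in T$ such that
\begin{enumerate}
\item $E_{t_0}$ is a supersingular elliptic curve,
\item $E_{t_1}$ consists of two copies of $\p^1$ glued along $0$ and along $\infty$, and
\item all other fibers are ordinary elliptic curves.
\end{enumerate}
Fix a polarization of $X$ and a degree $d$, and set
$$
P:=\bar M_{1,2}(X,d)\times_{\bar M_{1,2}}T .
$$
This Artin stack is proper over $T$; see \cite{ao} and \cite[Prop.~2.14]{tx}. It carries a universal curve $\pi:\Gamma\to P$ and a map $g:\Gamma\to X$. The stabilization $\kappa:\Gamma\to E\times_TP$ contracts trees of rational curves, and $R\kappa_*\OO=\OO$ after every base change. Let $H\subset P$ be the open subscheme parametrizing morphisms $f:E_t\to X$ with $H^1(E_t,f^*T_X)=0$. It is smooth over $T$.
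\end{say}

\begin{lem}\label{move.lem}
Let $N\to T$ be a flat, separated, quasi-finite, commutative group scheme and $s,t\in T(k)$. Assume that
\begin{enumerate}
\item $N$ is \'etale over a neighborhood of $s$ and $N_s=0$, and
\item $N$ is finite over a neighborhood of $t$.
\end{enumerate}
Let $\tau$ be an $N$-torsor on a connected component $P'$ of $P$. Then $\tau$ is trivial on $H_t\cap P'$.
\end{lem}

Proof. Near $s$, the group $N$ is a constructible \'etale sheaf with zero stalk at $s$. By proper base change \cite[Thm.~1.3]{olsson}, $\tau$ is trivial on $P'\times_TT'$ for some connected \'etale neighborhood $T'\to T$ of $s$.

Let $\bar T$ be the normalization of $T$ in $k(T')$, and pick $\bar t\in\bar T$ over $t$. The scheme $\bar H:=(H\cap P')\times_T\bar T$ is smooth over $\bar T$, hence normal. Near the fiber $\bar H_{\bar t}=H_t\cap P'$, the torsor $\tau$ is finite over $\bar H$ and has a section over a dense open set. By normality this section extends across the fiber. \qed

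\begin{say}[From gerbes to torsors]\label{transgr}
Let $G$ be $\z/p$ or $\mu_p$ and $\xi\in H^2(X,G)$, represented by a gerbe. Assume that $g^*\xi$ is trivial locally in the flat topology of a component $P'\subset P$. The sheaf of isomorphism classes of its trivializations is then a torsor $\tau(\xi)$ on $P'$ under $R^1\pi_*G$. Since $\kappa$ contracts only rational trees, $R^1\pi_*G$ is pulled back from $T$. We describe it in the two cases.

(\ref{transgr}.1) For $G=\z/p$ we have $R^2\pi_*G=0$, so the assumption always holds. The sheaf $R^1\pi_*G$ is the kernel $N_1$ of $F-1$ on the line bundle with fibers $H^1(E_t,\OO)$, where $F$ is the Frobenius. The group scheme $N_1$ is \'etale over $T$. It is finite over $T\setminus\{t_0\}$, and its fiber over $t_0$ is zero. Thus (\ref{move.lem}) applies to $N_1$ with $(s,t)=(t_0,t_1)$.

(\ref{transgr}.2) For $G=\mu_p$ we have $R^1\pi_*G=J[p]$, where $J:=\pic^0(E/T)$ parametrizes line bundles of degree 0 on every component. Factor multiplication by $p$ as
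$$
J\stackrel{F}{\longrightarrow}J^{(p)}\stackrel{V}{\longrightarrow}J,
$$
and set $N_2:=\ker V$. Then $F$ maps $J[p]$ to $N_2$. The group scheme $N_2$ is finite and flat over $T\setminus\{t_1\}$. Since $V$ is an isomorphism on $J_{t_1}=\mathbb G_m$, it is \'etale near $t_1$, with zero fiber there. Thus (\ref{move.lem}) applies to $N_2$ with $(s,t)=(t_1,t_0)$.
\end{say}

\section{Proofs of the theorems}

We begin by deducing (\ref{tate.thm}) and (\ref{witt.thm}.1) from (\ref{lef.thm}). Then we prove (\ref{lef.thm}), starting with its second part. The section ends with (\ref{witt.thm}.2) and (\ref{four.cor}).

\begin{lem}\label{closed.lem}
Assume (\ref{lef.thm}.2). Then $H^1(X,Z^1)\to H^1(X,\Omega^1_X)$ is an isomorphism. Thus $C$ acts on $H^1(X,\Omega^1_X)$, and $\deg_f C\beta=(\deg_f\beta)^{1/p}$ for every $f:\p^1\to X$.
\end{lem}

Proof. On a ruled surface, $H^1(\Omega^1)$ is spanned by divisor classes, and these are closed. By (\ref{lef.thm}.2) the map $d:H^1(X,\Omega^1_X)\to H^1(X,\Omega^2_X)$ is therefore zero. By (\ref{facts}.1), so is $H^1(X,\Omega^1_X)\to H^1(X,B^2)$. As $H^0(X,B^2)=0$, the isomorphism follows from $0\to Z^1\to\Omega^1_X\to B^2\to0$. The formula holds because $C$ commutes with pull-back. \qed

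\medskip

Recall the higher cycles and boundaries. They are defined by $Z_0=\Omega^1$, $B_0=0$ and
$$
Z_{m+1}=C^{-1}(Z_m)\subset Z^1,\qquad B_{m+1}=C^{-1}(B_m)\subset Z^1 .
$$
Then $C^m$ identifies $Z_m/B_m$ with $\Omega^1$, and $dC^{m-1}$ identifies $Z_{m-1}/Z_m$ with $B^2$. The sheaf $B_m$ is an iterated extension of copies of $B^1$. All of this is compatible with pull-back \cite[0.2.2]{ill79}.

\begin{prop}\label{bound.prop}
Assume (\ref{lef.thm}.2). Then $h^2(X,Z_m)$ and $h^2(X,B_m)$ are bounded independently of $m$.
\end{prop}

Proof. Set $Q_m:=\Omega^1/Z_m$, and let $S\to X$ be as in (\ref{lef.thm}.2). On both $X$ and $S$ there are exact sequences
$$
0\to B^2\to Q_m\to Q_{m-1}\to0 .
$$
As $H^0(S,\Omega^2_S)=0$, they show that $H^0(S,Q_m)=0$ for every $m$. By (\ref{facts}.1) and (\ref{lef.thm}.2), the map $H^1(X,B^2)\to H^1(S,B^2)$ is injective.

We show by induction that $H^1(X,Q_m)\to H^1(S,Q_m)$ is injective. An element of the kernel maps to zero in $H^1(X,Q_{m-1})$, so it comes from some $y\in H^1(X,B^2)$. Since $H^0(S,Q_{m-1})=0$, the pull-back of $y$ to $S$ is zero. Hence $y=0$.

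On $S$ we have $H^2(S,\OO_S)=0$. As $\dim S=2$, this gives $H^2(S,B^1)=0$, and so $H^2(S,B_m)=0$. Thus $h^2(S,Z_m)\le h^2(S,\Omega^1_S)$, and
$$
h^1(X,Q_m)\le h^1(S,Q_m)\le h^1(S,\Omega^1_S)+h^2(S,\Omega^1_S).
$$
Finally, $h^2(X,Z_m)\le h^1(X,Q_m)+h^2(X,\Omega^1_X)$ and $h^2(X,B_m)\le h^1(X,\Omega^1_X)+h^2(X,Z_m)$. \qed

\begin{say}[Proof of (\ref{lef.thm})$\Rightarrow$(\ref{witt.thm}.1)]
By (\ref{closed.lem}), $1-C$ is a map of $H^1(X,\Omega^1_X)$ to itself. It is surjective, since $k$ is algebraically closed. Let $\iota:H^2(X,Z^1)\to H^2(X,\Omega^1_X)$ be the natural map. Then (\ref{gerbe.rem}.1) gives
$$
H^3(X,\mu_p)=H^2(X,\nu(1))=K:=\{w\in H^2(X,Z^1):Cw=\iota w\}.
$$
There is an exact sequence
$$
0\to Z_m\to (Z^1)^{m}\to(\Omega^1_X)^{m-1}\to0,
$$
whose maps are $\omega\mapsto(\omega,C\omega,\dots,C^{m-1}\omega)$ and $(z_i)\mapsto(Cz_i-z_{i+1})$. Hence $H^2(X,Z_m)$ maps onto
$$
K_m:=\{(w_0,\dots,w_{m-1})\in H^2(X,Z^1)^m: Cw_i=\iota w_{i+1}\}.
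$$
This map is $k$-linear if $\lambda\in k$ acts on the $i$th coordinate by $\lambda^{1/p^i}$.

Suppose that $u_1,\dots,u_m\in K$ are linearly independent over $\f_p$. We claim that the vectors $(u_j,\dots,u_j)\in K_m$ are linearly independent over $k$. Take a relation with coefficients $\lambda_j$. Write $\lambda_j=\sum_s c_{js}e_s$, where $c_{js}\in\f_p$ and $e_1,\dots,e_r\in k$ are $\f_p$-independent, with $r\le m$. The relation says that
$$
\sum_s e_s^{1/p^i}\Bigl(\sum_jc_{js}u_j\Bigr)=0\quad\mbox{for } 0\le i<m .
$$
The Moore matrix $(e_s^{1/p^i})_{0\le i<r}$ is invertible. Thus every inner sum is zero, and so is every $c_{js}$. This proves the claim, and gives $h^2(X,Z_m)\geq m$. By (\ref{bound.prop}) such an $m$ is bounded, so $K$ is finite.

Next set $L_m:=H^3(X,W_m\OO_X)$ and $L:=\varprojlim L_m=H^3(X,W\OO_X)$. The $L_m$ have finite length. Serre's exact sequence \cite[\S7]{serre}
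$$
0\to W_m\OO_X\stackrel{F}{\longrightarrow}W_m\OO_X\to B_m\to0
$$
shows that the kernel of $F$ on $L_m$ has length at most $h^2(X,B_m)$. The cokernel has the same length as the kernel. By (\ref{bound.prop}), $L/FL$ has finite length. So does $L/VL\subset H^3(X,\OO_X)$, and hence so does $L/pL$. As $L_m$ is killed by $p^m$, it follows that $L$ is finitely generated over $W(k)$.

The group $L\otimes\mathbb Q$ is the part of the third crystalline cohomology with slopes $<1$ \cite[II.3.5]{ill79}. It is zero for rationally connected varieties \cite{esnault}. Thus $L$ has finite length. \qed
\end{say}

\begin{say}[Proof of (\ref{lef.thm})$\Rightarrow$(\ref{tate.thm})]\label{tate.pf}
Set $h:=h^1(X,\Omega^1_X)$. By (\ref{lef.thm}.1) and the formula in (\ref{closed.lem}), $C$ is injective, hence bijective, on $H^1(X,\Omega^1_X)$. By (\ref{gerbe.rem}.1), $H^1(X,\nu(1))$ is the set of its fixed vectors. Therefore
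$$
H^2(X,\mu_p)\otimes_{\f_p}k\cong H^1(X,\Omega^1_X), \eqno{(\ref{tate.pf}.1)}
$$
and $H^1(X,\nu(1))$ has order $p^h$.

We use the following case of Milne's duality theorem \cite[1.11]{mil86}. If $H^i(X,\nu(r))$ and $H^{i+1}(X,\nu(r))$ are both finite, then $H^{n-i}(X,\nu(n-r))$ is finite and dual to $H^i(X,\nu(r))$. By (\ref{witt.thm}.1) this applies with $i=r=1$. So $H^{n-1}(X,\nu(n-1))$ has order $p^h$.

By (\ref{lef.thm}.1) and Serre duality, there are rational curves $R_1,\dots,R_h\subset X$ whose classes form a basis of $H^{n-1}(X,\Omega^{n-1}_X)$. Their classes in $H^{n-1}(X,\nu(n-1))$ are then $\f_p$-independent, so they generate this group.

Now use the exact sequences \cite[Lemme~3]{css}
$$
0\to W_{m-1}\Omega^{n-1}_{\log}\stackrel{p}{\longrightarrow}W_m\Omega^{n-1}_{\log}\to\nu(n-1)\to0 .
$$
By induction on $m$, the $R_j$ generate $H^{n-1}(X,W_m\Omega^{n-1}_{\log})$ for every $m$. These groups are thus finite quotients of $\z_p^h$. By compactness, $\z_p^h$ maps onto their inverse limit. \qed
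\end{say}

\begin{say}[Idea of the proof of (\ref{lef.thm})]
In view of (\ref{split.lem}), a class in $H^1(X,\Omega^r_X)$ is determined by its restrictions to the groups $H^1(\p^1,f^*\Omega^r_X)$. The hypotheses of (\ref{lef.thm}) control only a small quotient of these, namely the contraction with the tangent vector of the curve.

For $r=2$ the rest is recovered by differentiating along deformations of $f$. The second infinitesimal neighborhood of the curve is enough.

For $r=1$ no local argument works, and the properness of $X$ has to be used. By the case $r=2$ the class is closed, and the Cartier operator then reduces the problem to $\alpha_p$-gerbes and $\mu_p$-gerbes. Consider maps from a supersingular elliptic curve to $X$. An $\alpha_p$-gerbe gives a function on their moduli space, which is constant by properness. A $\mu_p$-gerbe gives a torsor, which is trivial by (\ref{move.lem}). In both cases the derivative of this object is the restriction that we need.
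\end{say}

\begin{say}[Proof of (\ref{lef.thm}.2)]
Let $\eta\in H^1(X,\Omega^2_X)$. For an affine $k$-scheme $U$, the sheaf $\Omega^1_{\p^1}\boxtimes\Omega^1_U$ is a direct summand of $\Omega^2_{\p^1\times U}$. Given a map $\p^1\times U\to X$, the pull-back of $\eta$ thus has a component in
$$
H^1(\p^1,\Omega^1_{\p^1})\otimes H^0(U,\Omega^1_U)=H^0(U,\Omega^1_U).
$$
This commutes with base change, so we get a 1-form $\Theta(\eta)$ on $M$.

\begin{claim}\label{theta.claim}
If $\Theta(\eta)=0$ then $\eta=0$.
\end{claim}

Let $f$ be very free, with coordinate $z$ on $\p^1$. Let $v,w\in H^0(\p^1,f^*T_X)$ be sections that vanish at $\infty$. Let $Y$ be the total space of $\OO_{\p^1}(1)^2$, with fiber coordinates $x,y$ over $z\neq\infty$. Let $Y_j$ be the $j$th infinitesimal neighborhood of the zero section.

The pair $v,w$ defines an extension $Y_1\to X$ of $f$ whose derivatives in $x$ and $y$ are $v$ and $w$. The obstruction to extending it further to a map $\Phi:Y_2\to X$ lies in $H^1(\p^1,f^*T_X(-2))^3$, which is zero.

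Represent $\Phi^*\eta$ by a \v Cech cocycle for the cover $\{z\ne\infty\}$, $\{z\neq0\}$. Modulo $(x,y)^2$ it has the form
$$
a\,dx\wedge dy+dz\wedge(b\,dx+c\,dy),\qquad a,b,c\in k[z,z^{-1}][x,y]/(x,y)^2 .
$$
Write $a_0:=a(z,0,0)$ and $b=b_0(z)+xb_1(z)+yb_2(z)$.

Set $\mathfrak m:=(x_0,x_1,y_0,y_1)$ and $U:=\spec k[x_0,x_1,y_0,y_1]/\mathfrak m^3$. The sections $x=x_0+x_1z$, $y=y_0+y_1z$ of $Y$ give a map $\p^1\times U\to Y_2$. Composing it with $\Phi$ gives $U\to M$. Modulo $\mathfrak m^2$, the pull-back of $\Theta(\eta)$ to $U$ is
$$
\Res_{z=0}\Bigl[(b-y_1a)(dx_0+z\,dx_1)+(c+x_1a)(dy_0+z\,dy_1)\Bigr]dz .
$$
By assumption this is zero. The coefficients of $y_1\,dx_0$ and of $y_0\,dx_1$ give
$$
\Res_{z=0}\,(zb_2-a_0)\,dz=0\qquad\mbox{and}\qquad \Res_{z=0}\,zb_2\,dz=0 .
$$
Therefore $\Res_{z=0}a_0\,dz=0$.

This residue is the Serre duality pairing of the image of $\eta$ in $H^1(\p^1,f^*\Omega^2_X)$ with
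$$
v\wedge w\,dz\in H^0\bigl(\p^1,\textstyle\bigwedge^2f^*T_X\otimes\Omega^1_{\p^1}\bigr).
$$
Since $f^*T_X(-1)$ is a sum of line bundles of nonnegative degree, such elements span the latter space. So $\eta$ is zero in $H^1(\p^1,f^*\Omega^2_X)$, and (\ref{split.lem}) proves the claim.

Now let $\eta\ne0$. As $M$ is smooth, $\Theta(\eta)$ has nonzero restriction to some smooth, affine curve $U\subset M$. Compactify $U$ and resolve the indeterminacy of the map from $\p^1\times\bar U$ to $X$. We get a ruled surface on which the pull-back of $\eta$ is nonzero. Since $H^1(X,\Omega^2_X)$ is finite dimensional, finitely many such surfaces suffice. \qed
\end{say}

\begin{say}[Proof of (\ref{lef.thm}.1)]\label{lef1.pf}
By (\ref{closed.lem}), the classes of degree 0 on all rational curves form a $C$-stable subspace of $H^1(X,\Omega^1_X)$. If this subspace is nonzero, it contains some $\beta\neq0$ with $C\beta=0$ or with $C\beta=\beta$. By (\ref{gerbe.rem}) we can then write $\beta=\delta(\xi)$, where $\xi$ is in $H^2(X,\alpha_p)$ or in $H^2(X,\mu_p)$, respectively. We show that $\beta=0$ in both cases.

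Set $E_0:=E_{t_0}$, and fix a finite map $\phi:E_0\to\p^1$ of degree prime to $p$. Let $f_0:\p^1\to X$ be any very free map and $f:=f_0\circ\phi$. Then $f^*T_X$ is a sum of line bundles of positive degree, so $f$ is a point of $H_{t_0}$ for a suitable $d$. It is enough to prove that
$$
\langle f^*\beta,v\rangle=0\ \mbox{ in } H^1(E_0,\OO_{E_0})\quad\mbox{for every } v\in H^0(E_0,f^*T_X). \eqno{(\ref{lef1.pf}.1)}
$$
Indeed, Serre duality then shows that $\beta$ is zero in $H^1(E_0,f^*\Omega^1_X)$. Taking the trace along $\phi$, it is zero in $H^1(\p^1,f_0^*\Omega^1_X)$. So $\beta=0$ by (\ref{split.lem}).

\medskip
\emph{The case of $\alpha_p$.} Let $e$ be a generator of $H^1(E_0,\OO_{E_0})$. For an affine scheme $U\to P_{t_0}$ we have
$$
H^1(\Gamma_U,\OO)=\OO(U)\cdot e,\qquad H^2(\Gamma_U,\OO)=0 .
$$
The Frobenius is zero on the first group, because $E_0$ is supersingular. Hence $H^2(\Gamma_U,\alpha_p)=\OO(U)\cdot e$, functorially in $U$. Thus $g^*\xi=u\cdot e$ for a regular function $u$ on $P_{t_0}$.

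As $P_{t_0}$ is proper and $H_{t_0}$ is smooth, $u$ is locally constant on $H_{t_0}$. For affine open $U\subset H_{t_0}$, the component of $g^*\beta=\delta(u\cdot e)$ in $H^0(U,\Omega^1_U)\otimes H^1(E_0,\OO_{E_0})$ is $du\otimes e$, up to sign. This is zero, and its value on the tangent vector $v$ is $\langle f^*\beta,v\rangle$. This proves (\ref{lef1.pf}.1).

\medskip
\emph{The case of $\mu_p$.} On a smooth projective curve, $H^2(\mu_p)=\z/p$ injects into $H^1(\Omega^1)=k$. So $\xi$ has degree 0 on every rational curve, and hence also on $f$. Let $P'\subset P$ be the connected component containing $f$. We first check the assumption of (\ref{transgr}).

Let $U\to P'$ be a scheme of finite type and $q\in U(k)$. Represent the Brauer class of $\xi$ by a Severi--Brauer scheme over $X$. By Tsen's theorem, its pull-back to $\Gamma_q$ is a projective bundle. A sufficiently negative line subbundle gives a section whose normal bundle has no $H^1$. This section extends over an \'etale neighborhood of $q$. Over that neighborhood, $g^*\xi=c_1(\mathcal L)$ for a line bundle $\mathcal L$.

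It follows that the total degree of $\xi$ on the fibers of $\pi$ is locally constant, so it is zero on $P'$. Each fiber has at most one component that is not rational. Therefore $\deg\mathcal L$ is divisible by $p$ on every component of $\Gamma_q$. After shrinking the neighborhood, there are sections through all these components. Twisting $\mathcal L$ by $p$th powers of such sections, we may assume that $\mathcal L$ is a point of $J$. Multiplication by $p$ on $J$ is faithfully flat. So $g^*\xi$ is locally trivial in the flat topology, and $\tau(\xi)$ is locally the torsor of $p$th roots of $\mathcal L$.

Push $\tau(\xi)$ out to an $N_2$-torsor. Locally it is $V^{-1}(\mathcal L)$. By (\ref{transgr}.2) and (\ref{move.lem}), it is trivial on $H_{t_0}\cap P'$.

Now restrict to the tangent vector $v:\spec k[\epsilon]\to H_{t_0}$ at $f$. Here $g^*\xi=c_1(\mathcal L)$ with $\mathcal L\in J_{t_0}(k[\epsilon])$, and the triviality says that
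$$
\mathcal L\in V\bigl(J_{t_0}^{(p)}(k[\epsilon])\bigr).
$$
Since $E_0$ is supersingular, the differential of $V$ is zero. So $\mathcal L$ is pulled back from a line bundle on $E_0$. The class $g^*\beta=\delta(c_1(\mathcal L))$ on $E_0\times\spec k[\epsilon]$ therefore has no $d\epsilon$-component. That component is $\langle f^*\beta,v\rangle$, so (\ref{lef1.pf}.1) holds. \qed
\end{say}

For (\ref{witt.thm}.2) we also need to handle $\z/p$-gerbes. The descent step below follows \cite{tx}.

\begin{prop}\label{zp.prop}
$H^2(X,\z/p)=0$.
\end{prop}

Proof. Fix $x\in X(k)$. We use the following variant \cite[Prop.~3.2]{tx} of Koll\'ar's theorem \cite[Thm.~3]{kol03}. There is a smooth, irreducible family $U$ of very free maps with $f(0)=x$ such that
$$
U\to X,\qquad f\mapsto f(\infty),
$$
is smooth and surjective, with geometrically integral generic fiber. In particular the fiber powers of $U$ over $X$ are connected.

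Let $\mathcal G$ be a $\z/p$-gerbe on $X$, with class $\xi$, and choose an object of $\mathcal G$ over $x$. Since $H^i(\p^1,\z/p)=0$ for $i>0$, this object extends uniquely from $\{0\}\times U$ to an object $\sigma$ over $\p^1\times U$. Let $\sigma_\infty$ be its restriction to $\{\infty\}\times U$. On $Q:=U\times_XU$ consider the $\z/p$-torsor
$$
\tau_Q:=\operatorname{Isom}(p_1^*\sigma_\infty,\,p_2^*\sigma_\infty).
$$

A point of $Q$ is a pair of very free maps that agree at $0$ and at $\infty$. It is thus a map $f:E_{t_1}\to X$, and $H^1(E_{t_1},f^*T_X)=0$. This gives $Q\to H_{t_1}$. Locally on $Q$, every trivialization of $\mathcal G$ on $E_{t_1}\times Q$ is isomorphic to $p_1^*\sigma$ and $p_2^*\sigma$ on the two components, glued by the identity along $0$. Its isomorphism class is determined by the gluing along $\infty$. Hence $\tau_Q$ is the pull-back of $\tau(\xi)$. It is trivial by (\ref{transgr}.1) and (\ref{move.lem}).

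Choose the section of $\tau_Q$ that is the identity on the diagonal of $Q$. It satisfies the cocycle condition on the diagonal of $U\times_XU\times_XU$. As this scheme is connected, the condition holds everywhere. Thus $\sigma_\infty$ descends to $X$, and $\xi=0$. \qed

\begin{say}[Proof of (\ref{witt.thm}.2) and (\ref{four.cor})]
We saw in (\ref{tate.pf}) that $C$ is injective on $H^1(X,Z^1)$. Together with $H^0(X,\Omega^1_X)=0$, this gives $H^1(X,B^1)=0$. The sequence
$$
0\to\OO_X\stackrel{F}{\longrightarrow}\OO_X\to B^1\to0
$$
then shows that $F$ is bijective on $H^2(X,\OO_X)$. So this space is spanned by $F$-fixed vectors. These come from $H^2(X,\z/p)$ by the Artin--Schreier sequence. Thus $H^2(X,\OO_X)=0$ by (\ref{zp.prop}), and $H^2(X,W_m\OO_X)=0$ for every $m$.

If also $H^4(X,\OO_X)=0$, we get exact sequences
$$
0\to H^3(X,\OO_X)\to H^3(X,W_m\OO_X)\to H^3(X,W_{m-1}\OO_X)\to0 .
$$
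The inverse limit has finite length by (\ref{witt.thm}.1). This forces $H^3(X,\OO_X)=0$.

For (\ref{four.cor}), note that $H^n(X,\OO_X)$ is dual to $H^0(X,\Omega^n_X)=0$, and $H^1(X,\OO_X)=0$ by \cite{bds, gou}. The remaining degrees are covered by (\ref{witt.thm}.2). \qed
\end{say}

\section{Applications to divisors and degenerations}

Combining (\ref{tate.pf}.1) with the $\ell$-adic result of Tian and Xu gives a statement that does not mention cohomology.

\begin{cor}
Let $X$ be a smooth, projective, SRC variety over $k$. Then every homomorphism $\pic(X)\to\z$ is given by intersection with an integral linear combination of rational curves. In particular, if $\pic(X)\cong\z$, then the degrees of the rational curves on $X$ have greatest common divisor $1$. Moreover
$$
h^1(X,\Omega^1_X)=\operatorname{rank}\pic(X)+\dim_{\f_p}\Br(X)[p].
$$
\end{cor}

Proof. The group $\pic(X)$ is finitely generated, since $H^1(X,\OO_X)=0$. Let $\ell$ be any prime, and let $\mathcal L$ be a line bundle whose degree on every rational curve is divisible by $\ell$. Then the class of $\mathcal L$ in $H^2(X,\mu_\ell)$ is zero. For $\ell\ne p$ this is \cite[Thm.~1.6]{tx}. For $\ell=p$ it follows from (\ref{lef.thm}.1) and (\ref{tate.pf}.1). So $\mathcal L$ is an $\ell$th power.

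Applied to torsion line bundles, this shows that the finite group $\pic(X)_{\rm tors}$ is divisible, hence zero. It then shows that rational curves generate $\Hom(\pic(X),\z)$ modulo every prime, so they generate it. The formula follows from (\ref{tate.pf}.1) and the Kummer sequence. \qed

\medskip

The vanishing for fourfolds also controls degenerations of threefolds. The special fibers below can be singular or nonreduced.

\begin{cor}
Let $X$ be a smooth, projective fourfold over $k$, and $f:X\to\p^1$ a morphism whose geometric generic fiber is smooth, connected and SRC. Then $R^if_*\OO_X=0$ for $i>0$. Every scheme theoretic fiber $X_t$ satisfies
$$
H^0(X_t,\OO_{X_t})=k\qquad\mbox{and}\qquad H^i(X_t,\OO_{X_t})=0\quad\mbox{for } i>0.
$$
\end{cor}

Proof. By \cite{jo-st}, $f$ has a section. It lies in the smooth locus of $f$, since $X$ is smooth. Attaching very free curves in the fibers and smoothing gives a section with ample normal bundle \cite[IV.6.10]{kol96}. Thus $X$ is SRC.

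By (\ref{four.cor}) applied to the geometric generic fiber, the sheaves $R^if_*\OO_X$ have finite support for $i>0$. As $f_*\OO_X=\OO_{\p^1}$, the Leray spectral sequence gives $H^0(\p^1,R^if_*\OO_X)=H^i(X,\OO_X)$. This is zero by (\ref{four.cor}) applied to $X$. Hence $Rf_*\OO_X=\OO_{\p^1}$. The assertion on fibers follows by base change, since $f$ is flat. \qed

\end{document}
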